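\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\mloc{M_{\rm loc}}
\newcommand\Omegawk{\Omega_{\rm wk}}
\newcommand\sa{{\rm sa}}
\newcommand\id{{\rm id}}
\newcommand\cU{\mathcal U}
\newcommand\cE{\mathcal E}
\newcommand\cB{\mathcal B}
\newcommand\cN{\mathcal N}
\renewcommand\labelenumi{{\rm(\roman{enumi})}}

\title{Injective Envelopes of Arbitrary C$^*$-algebras\\ as Algebras of Operator Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The injective envelope $I(A)$ of an arbitrary unital C$^*$-algebra $A$ is determined explicitly.
Let $F$ be the Fermion algebra. The pure states of $F\otimes A$ give rise to a Kaplansky--Hilbert
module, and $I(A)$ is the algebra of those endomorphisms of this module that commute with the left
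action of $F$ and the right action of the unitary group of $F\otimes A$. If $A$ is separable, then
$I(A)$ consists of the elements of $A^{**}$ that have the Baire property as functions of these pure
states, modulo the elements that vanish off a meagre set. The method also characterises the
inclusions that have a unique pseudo-expectation. Finally, we show that $F$ cannot be omitted: for
separable $A$, the regular monotone completion and the second-order local multiplier algebra are
injective only when $A$ has an essential postliminal ideal.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

Every C$^*$-algebra $A$ lies at the bottom of a chain of enveloping algebras
\[
A\,\subset\,\mloc(A)\,\subset\,\mloc(\mloc(A))\,\subset\,\overline A\,\subset\,I(A)\,,
\]
formed by its local multiplier algebras \cite{Ara--Mathieu-book,frank--paulsen2003}, its regular
monotone completion \cite{hamana1981}, and its injective envelope \cite{hamana1979}. The last of
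these is obtained by using Zorn's Lemma to select a minimal completely positive idempotent, whose
range is then given a new product. That construction gives little indication of what the elements
of $I(A)$ are.

For abelian algebras there is a classical answer, which comes from the work of Dixmier
\cite{dixmier1951} and Gleason \cite{gleason1958}: $I(C(X))$ is the algebra of bounded functions on
$X$ with the Baire property, modulo those that vanish off a meagre set. Hamana \cite{hamana1982}
treated $C_0(T)\otimes K(H)$. Argerami, Farenick, and Massey \cite{afm,afm2} showed that the
injective envelope of a spatial continuous trace C$^*$-algebra is the endomorphism algebra of a
module $\Omegawk$ of weakly continuous vector fields. All of these algebras are of type I. For
antiliminal algebras there are results on the type of $I(A)$ (see \cite{argerami--farenick}), but
we know of no earlier concrete description, even for a UHF algebra.

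The main purpose of this paper is to give such a description for every C$^*$-algebra. One would
expect to use operator fields over the pure states of $A$, modulo meagre sets, as Wright
\cite{wright1976} did in constructing the regular $\sigma$-completion. We use instead the pure
states of $F\otimes A$, where $F$ is the Fermion algebra, and we keep the fields that commute with
$F$. The result is exactly $I(A)$. No choices enter the definition of this algebra, and its product
is the composition of operators. For separable $A$ we obtain the same formula as in the abelian
case:
\[
I(A)\;\cong\;
\frac{\{x\in A^{**}:\ \hat x \mbox{ has the Baire property}\}}
     {\{x\in A^{**}:\ \hat x \mbox{ vanishes off a meagre set}\}}\,,
\]
where $\hat x$ is the function $\varphi\mapsto x(\varphi|_A)$ on the pure state space of
$F\otimes A$.

A second purpose is to decide when the smaller algebras in the chain already exhaust $I(A)$. Frank
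and Paulsen \cite{frank--paulsen2003} raised this question for $\mloc(A)$, and Somerset
\cite{somerset2000} showed that $\mloc(\mloc(A))$ is large enough if $A$ is separable and
postliminal. We prove a strong converse. If a separable $A$ has no essential postliminal ideal,
then $I(A)$ is not the monotone closure of any separable subalgebra. In particular, the regular
completion of the Fermion algebra is not injective. Hyperfinite monotone complete factors that are
not injective were already known from work of Hjorth and Kechris on equivalence relations (see
\cite{hjorth--kechris1996,saito--wright2013}); we make no use of those examples.

Two of our techniques are adapted from elsewhere. The Hahn--Banach argument in Lemma
\ref{lemma:detect} is modelled on the derivation of Powers' averaging property from
C$^*$-simplicity by Haagerup \cite{haagerup2016} and Kennedy \cite{kennedy2020}. The patching in
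Proposition \ref{prop:split} is a quantitative form of the method of quasicentral approximate units
\cite{arveson1977}.

The results are arranged as follows. In Section \ref{section:generic} we prove that an inclusion
$A\subset B$ has a unique pseudo-expectation if and only if, for each $x\in F\otimes B$, all
extensions of a generic pure state of $F\otimes A$ agree at $x$. Section \ref{section:fields}
contains the description of $I(A)$ for arbitrary $A$ (Theorem \ref{theorem:main}), and Section
\ref{section:baire} establishes the formula above (Theorem \ref{theorem:baire}). The converse of
Somerset's theorem is proved in Section \ref{section:local}, where we also see that $F$ cannot be
removed from the preceding results.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{section:preliminaries}

Throughout, $A$ is a unital C$^*$-algebra and inclusions preserve the unit. Nothing is lost by
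this, since a nonunital algebra has the same enveloping algebras $\mloc(A)$, $\overline A$, and
$I(A)$ as its unitisation. We write ucp for ``unital completely positive''. A ucp map that is a
homomorphism on a C$^*$-subalgebra is a bimodule map over that subalgebra.

The injective envelope \cite{hamana1979}, \cite[Chapter 15]{Paulsen-book} is an injective
C$^*$-algebra $I(A)\supset A$ with the following two properties. It is \emph{rigid}: the identity
is the only ucp map $I(A)\to I(A)$ that fixes $A$ pointwise. It is \emph{essential}: a ucp map on
$I(A)$ that is completely isometric on $A$ is completely isometric. In particular, every nonzero
closed ideal of $I(A)$ has nonzero intersection with $A$. If $A\subset B\subset I(A)$, then
$I(B)=I(A)$. Injective C$^*$-algebras are monotone complete, and so they are AW$^*$-algebras.

Let $F$ be the Fermion algebra, the closure of the union of full matrix algebras
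$\mathbb C=F_0\subset F_1\subset\cdots$ with $F_k\cong M_{2^k}(\mathbb C)$. We fix the notation
\[
C=F\otimes A\,,\qquad \cU=\mbox{the unitary group of } C\,,\qquad
P=\mbox{the pure state space of } C\,,
\]
and we identify $F$ and $A$ with $F\otimes 1$ and $1\otimes A$. The space $P$ has the weak$^*$
topology. For $\varphi\in P$, let $(\pi_\varphi,H_\varphi,\xi_\varphi)$ be the GNS triple. By
Kadison's transitivity theorem, every unit vector of $H_\varphi$ has the form
$\pi_\varphi(u)\xi_\varphi$ with $u\in\cU$. Each $u\in\cU$ gives a homeomorphism
$\varphi\mapsto\varphi^u=\varphi(u^*\cdot u)$ of $P$, and each $c\in C$ gives a continuous function
$\hat c(\varphi)=\varphi(c)$.

We need two theorems of Choquet about a compact convex set: its extreme points form a Baire space,
and the open slices containing an extreme point form a neighbourhood base at that point
\cite[\S\S25, 27]{Choquet-book}. A statement about $\varphi\in P$ is said to hold
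\emph{generically} if it holds off a meagre set.

\begin{definition}
Let $C(\Delta)$ be the C$^*$-algebra of bounded functions on $P$ with the Baire property, modulo
those that vanish generically. The class of a function $f$ is denoted by $[f]$.
\end{definition}

The projections of this algebra correspond to the regular open subsets of $P$, and its spectrum
$\Delta$ is a Stonean space. We often use the same letter for an element of $C(\Delta)$ and for a
function on $P$ that represents it.

\begin{lemma}\label{lemma:slices}
\begin{enumerate}
\item For every nonempty open $U\subset P$ there are $k$ and $h\in(F_k\otimes A)_\sa$ such that
$h\not\le0$ and $\{\varphi\in P:\varphi(h)>0\}\subset U$.
\item If $g\in C(\Delta)$ is real and $g\not\le0$, then there are $k$ and
$c\in(F_k\otimes A)_\sa$ such that $c\not\le0$ and $[\hat c]\le g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choquet's theorem on slices provides an $h_0\in C_\sa$ with the two properties in (i). For small
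$\delta>0$, choose $h_1\in(F_k\otimes A)_\sa$ within $\delta$ of $h_0$. Then $h=h_1-\delta$
satisfies $h\le h_0$ and $h\not\le0$.

In (ii), there are $\delta>0$ and a nonempty open set $U$ such that $g\ge\delta$ generically on
$U$. Take $h$ as in (i), let $m>0$ be the largest point of its spectrum, and choose $K$ with
$Km\ge\delta+\|g\|$. Put $c=\delta+K(h-m)$. The largest point of the spectrum of $c$ is $\delta$,
and $\hat c\le-\|g\|$ outside $U$. Hence $c\not\le 0$ and $[\hat c]\le g$.
\end{proof}

If $x$ is a self-adjoint element of a C$^*$-algebra $D\supset C$ and $\varphi\in P$, put
\[
x^\flat(\varphi)=\sup\{\varphi(c):c\in C_\sa,\ c\le x\}\,,\qquad
x^\sharp(\varphi)=\inf\{\varphi(c):c\in C_\sa,\ c\ge x\}\,.
\]
By the Hahn--Banach theorem, $[x^\flat(\varphi),x^\sharp(\varphi)]$ is the set of values taken at
$x$ by the states of $D$ that extend $\varphi$. The function $x^\flat$ is lower semicontinuous, and
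$x^\sharp=-(-x)^\flat$ is upper semicontinuous. Both are bounded by $\|x\|$, and both change by at
most $\|x-y\|$ when $x$ is replaced by $y$. Also, $(x+c)^\flat=x^\flat+\hat c$ for $c\in C_\sa$.

We shall recognise injective envelopes by means of the following criterion.

\begin{lemma}\label{lemma:recognition}
Let $R\supset A$ be a C$^*$-algebra. Assume that
\begin{enumerate}
\item[{\rm(a)}] there is a ucp map $\theta:I(A)\to R$ that fixes $A$ pointwise, and
\item[{\rm(b)}] for each $x\in R_\sa$ with $x\not\le0$ there are $k$ and
$c\in(F_k\otimes A)_\sa$ such that $c\not\le0$ and $c\le1\otimes x$ in $F_k\otimes R$.
\end{enumerate}
Then $\theta$ is a $*$-isomorphism of $I(A)$ onto $R$.
\end{lemma}

\begin{proof}
Extend $\id_A$ to a ucp map $\chi:R\to I(A)$. By rigidity, $\chi\circ\theta=\id$. If $x$ and $c$
are as in (b), then $c=(\id\otimes\chi)(c)\le1\otimes\chi(x)$, and so $\chi(x)\ne0$. Thus $\chi$ is
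one-to-one and $\theta=\chi^{-1}$. A unital complete order isomorphism between C$^*$-algebras is a
$*$-isomorphism.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generic Extensions of Pure States}\label{section:generic}

A \emph{pseudo-expectation} for an inclusion $A\subset B$ is a ucp map $B\to I(A)$ that fixes $A$
pointwise \cite{pitts--zarikian2015}. One always exists, and rigidity says that it is unique when
$B=I(A)$. Kwa\'sniewski and Meyer \cite{kwasniewski--meyer2022} proved that it is unique whenever a
dense set of pure states of $A$ extend uniquely to $B$, and they obtained converses for crossed
products. We shall see in Section \ref{section:local} that the converse is false in general. It
becomes true after tensoring with $F$.

\begin{theorem}\label{theorem:generic}
The following statements are equivalent for an inclusion $A\subset B$.
\begin{enumerate}
\item The inclusion has a unique pseudo-expectation.
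\item For every $x\in(F\otimes B)_\sa$, the equality $x^\flat=x^\sharp$ holds generically on $P$.
\end{enumerate}
If $B$ is separable, they are also equivalent to:
\begin{enumerate}
\item[{\rm(iii)}] the pure states of $F\otimes A$ that have a unique state extension to
$F\otimes B$ are dense in $P$.
\end{enumerate}
In particular, {\rm(ii)} holds for $B=I(A)$.
\end{theorem}

The proof depends on the next lemma, which shows what $F$ is for. It supplies the matrix units that
turn a sum $\sum a_i^*ba_i$ into a single term $w^*bw$.

\begin{lemma}\label{lemma:detect}
Assume that $E$ is the only pseudo-expectation for $A\subset B$. If $b\in(F_k\otimes B)_\sa$ and
$(\id\otimes E)(b)\not\le0$, then $b^\flat(\varphi)>0$ for some $\varphi\in P$.
\end{lemma}

\begin{proof}
Write $A_k=F_k\otimes A$ and $B_k=F_k\otimes B$. We claim that there are $a\in(A_k)_\sa$ and
$a_1,\dots,a_n\in A_k$ such that
\begin{equation}\label{e:average}
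a\not\le0\qquad\mbox{and}\qquad a\le\sum_{i=1}^na_i^*ba_i\,.
\end{equation}
Suppose not. Let $\mathcal K$ be the convex cone of all finite sums $\sum a_i^*ba_i$ with
$a_i\in A_k$, and let $\mathcal C=(B_k)_+-\mathcal K$. If $d\in A_k\cap\mathcal C$, then $-d$ is
majorised by an element of $\mathcal K$, whence $d\ge0$. Every state of $A_k$ is therefore
nonnegative on $A_k\cap\mathcal C$. Since $(B_k)_\sa=\mathbb R1+\mathcal C$, the M.~Riesz extension
theorem extends it to a functional $\rho$ that is nonnegative on $\mathcal C$. That is, $\rho$ is a
state of $B_k$ with $\rho(d^*bd)\le0$ for all $d\in A_k$.

Compress the GNS representation of $\rho$ to the closure of $\pi_\rho(A_k)\xi_\rho$, and form the
direct sum of these compressions over all states of $A_k$. This gives a ucp map $\Psi:B_k\to B(H)$
that restricts to a faithful representation of $A_k$ and satisfies $\Psi(b)\le0$. As
$F_k\otimes I(A)$ is injective, there is a ucp map $\beta:B(H)\to F_k\otimes I(A)$ such that
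$\beta\circ\Psi$ fixes $A_k$ pointwise. Being an $F_k$-bimodule map, $\beta\circ\Psi$ has the form
$\id\otimes E'$, where $E'$ is a pseudo-expectation. Hence $E'=E$ and $(\id\otimes E)(b)\le0$. This
contradiction proves \eqref{e:average}.

Choose nonzero matrix units $e_{ij}$, $1\le i,j\le n$, in $F_k'\cap F$. They commute with $B_k$, so
the element $w=\sum_ie_{i1}a_i$ of $C$ satisfies
\[
w^*bw\,=\,e_{11}\sum_{i=1}^na_i^*ba_i\,\ge\,e_{11}a\,.
\]
Because $C\cong(F_k'\cap F)\otimes A_k$, we have $e_{11}a\not\le0$. Choose $\psi\in P$ with
$\psi(e_{11}a)>0$. The inequality $e_{11}a\le\|b\|w^*w$ shows that $t=\psi(w^*w)$ is positive. Let
$\varphi=t^{-1}\psi(w^*\cdot w)$, which is a vector state of $\pi_\psi$ and hence is pure.

Let $\rho$ be any state of $F\otimes B$ that extends $\varphi$. The representation of $C$ on the
closure of $\pi_\rho(C)\xi_\rho$ is equivalent to $\pi_\psi$, by a unitary that takes $\xi_\rho$ to
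$t^{-1/2}\pi_\psi(w)\xi_\psi$. So this subspace contains a unit vector $\eta$ that induces $\psi$
on $C$ and satisfies $\pi_\rho(w)\eta=t^{1/2}\xi_\rho$. Consequently,
\[
t\rho(b)\,=\,\langle\pi_\rho(w^*bw)\eta,\eta\rangle\,\ge\,\psi(e_{11}a)\,.
\]
As $\rho$ was arbitrary, $b^\flat(\varphi)\ge t^{-1}\psi(e_{11}a)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:generic}]
Assume (i), and let $E$ be the pseudo-expectation. By norm approximation, it is enough to prove
(ii) for $x\in(F_k\otimes B)_\sa$. Put $y=(\id\otimes E)(x)$. For $\varepsilon>0$ the set
\[
O_\varepsilon=\{\varphi\in P:\ y^\sharp(\varphi)<x^\flat(\varphi)+\varepsilon\}
\]
is open. To see that it is dense, let $U\subset P$ be open and nonempty, and take $h$ as in Lemma
\ref{lemma:slices}(i). After increasing $k$ we may assume that $h\in F_k\otimes A$. Let $m>0$ be
the largest point of the spectrum of $h$, choose $K$ with $Km>2\|x\|+\varepsilon$, and let $\mu$ be
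the largest point of the spectrum of $y+Kh$. Note that $\mu\ge Km-\|x\|$. Lemma \ref{lemma:detect},
applied to $b=x+Kh-\mu+\varepsilon$, yields $\varphi\in P$ with
\begin{equation}\label{e:peak}
x^\flat(\varphi)+K\varphi(h)\,>\,\mu-\varepsilon\,.
\end{equation}
It follows that $K\varphi(h)>Km-2\|x\|-\varepsilon>0$, and so $\varphi\in U$. Moreover,
$y\le\mu-Kh$, and therefore
$y^\sharp(\varphi)\le\mu-K\varphi(h)<x^\flat(\varphi)+\varepsilon$ by \eqref{e:peak}. Thus
$O_\varepsilon$ meets $U$.

We conclude that $y^\sharp\le x^\flat$ generically. The same argument for $-x$ gives
$x^\sharp\le y^\flat$ generically. Hence
$x^\sharp\le y^\flat\le y^\sharp\le x^\flat$ generically, which proves (ii).

Now assume (ii). Let $E_1,E_2$ be pseudo-expectations, let $b\in B_\sa$, and put
$d=E_1(b)-E_2(b)$. The maps $\id\otimes E_i$ are positive and fix $C$, so
$b^\flat\le E_i(b)^\flat\le E_i(b)^\sharp\le b^\sharp$. Therefore
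\[
d^\flat\,\le\,d^\sharp\,\le\,E_1(b)^\sharp-E_2(b)^\flat\,\le\,b^\sharp-b^\flat\,.
\]
The right side vanishes on a dense set, so $d^\flat\le0$ on all of $P$ by lower semicontinuity.
Lemma \ref{lemma:detect}, applied to the inclusion $A\subset I(A)$, gives $d\le0$. By symmetry
$d=0$, and (i) holds.

Finally, (iii) implies (ii) because $\{x^\flat=x^\sharp\}$ is always a $G_\delta$ set. If $B$ is
separable, we obtain (iii) by applying (ii) to a countable dense subset of $(F\otimes B)_\sa$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equivariant Endomorphisms of $\Omegawk$}\label{section:fields}

Each $s\in\Delta$ determines a state $\varphi_s$ of $C$ by $\varphi_s(c)=[\hat c](s)$. Let
$(\pi_s,H_s,\xi_s)$ be its GNS triple, and define vector fields on $\Delta$ by
\[
\omega_c(s)=\pi_s(c)\xi_s\,,\qquad c\in C\,.
\]
These fields form a vector space, have continuous norms, and take a dense set of values in each
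fibre. Their local uniform limits therefore form a continuous Hilbert bundle
$(\Delta,\{H_s\}_{s\in\Delta},\Omega)$ \cite[10.2.3]{Dixmier-book}. As in \cite{afm}, let
$\Omegawk$ be the set of bounded vector fields $\nu$ such that
$s\mapsto\langle\nu(s),\omega(s)\rangle$ is continuous for every $\omega\in\Omega$. It suffices to
test this on the fields $\omega_c$.

We use the following results of \cite[Section 2]{afm}. For $\nu,\nu'\in\Omegawk$, the pointwise
inner product agrees off a meagre subset of $\Delta$ with a unique function
$\langle\nu,\nu'\rangle\in C(\Delta)$, and it does so everywhere if $\nu'\in\Omega$. With this
inner product, $\Omegawk$ is a Kaplansky--Hilbert module over $C(\Delta)$. It follows that the
algebra $B(\Omegawk)$ of bounded module endomorphisms is a type I AW$^*$-algebra
\cite[Theorems 6, 7]{kaplansky1953}, and hence is injective \cite[Proposition 5.2]{hamana1981}. We
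write $|\nu|=\langle\nu,\nu\rangle^{1/2}$.

The algebra $C$ acts on $\Omegawk$ from the left by
\[
(L_c\nu)(s)=\pi_s(c)\nu(s)\,.
\]
The $*$-homomorphism $L:C\to B(\Omegawk)$ is one-to-one, because
$\langle L_c\omega_1,\omega_1\rangle=[\hat c]$.

The group $\cU$ acts from the right. For $u\in\cU$, composition with $\varphi\mapsto\varphi^u$
defines an automorphism $\alpha_u$ of $C(\Delta)$. Write $\alpha_u(g)(s)=g(s^u)$, where
$s\mapsto s^u$ is a homeomorphism of $\Delta$. Then $\varphi_{s^u}=\varphi_s(u^*\cdot u)$, so there
is a unitary $V_{u,s}:H_{s^u}\to H_s$ that takes $\omega_c(s^u)$ to $\omega_{cu}(s)$ for all $c$.
Put
\[
(R_u\nu)(s)=V_{u,s}\,\nu(s^u)\,.
\]
Since $\langle(R_u\nu)(s),\omega_{cu}(s)\rangle=\langle\nu(s^u),\omega_c(s^u)\rangle$, the linear
map $R_u$ preserves $\Omegawk$. Its inverse is $R_{u^*}$, and
\begin{gather*}
R_u\omega_c=\omega_{cu}\,,\qquad R_uL_c=L_cR_u\,,\\
R_u(g\cdot\nu)=\alpha_u(g)\cdot R_u\nu\,,\qquad
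\langle R_u\nu,R_u\nu'\rangle=\alpha_u(\langle\nu,\nu'\rangle)\,.
\end{gather*}
Thus $x\mapsto R_uxR_u^{-1}$ is a $*$-automorphism of $B(\Omegawk)$ that fixes each $L_c$. The set
\[
\cE(A)=\{x\in B(\Omegawk):\ xL_f=L_fx \mbox{ and } xR_u=R_ux
\mbox{ for all } f\in F,\ u\in\cU\}
\]
is therefore a C$^*$-algebra, and it contains $L_a$ for every $a\in A$.

We can now state the main theorem of the paper.

\begin{theorem}\label{theorem:main}
For every unital C$^*$-algebra $A$, the map $a\mapsto L_a$ extends to a $*$-isomorphism of $I(A)$
onto $\cE(A)$.
\end{theorem}

Two lemmas are required.

\begin{lemma}\label{lemma:positive}
If $x\in B(\Omegawk)$ and $\langle x\omega_u,\omega_u\rangle\ge0$ for all $u\in\cU$, then $x\ge0$.
If $x$ commutes with every $R_u$, it is enough that $\langle x\omega_1,\omega_1\rangle\ge0$.
\end{lemma}

\begin{proof}
Fix $\nu\in\Omegawk$, $\varepsilon>0$, and a nonempty clopen set $W\subset\Delta$. Choose $s\in W$
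with $|\nu|(s)=\|\nu(s)\|$. Expanding the inner product shows that
$|\nu-\omega_c|(s)=\|\nu(s)-\omega_c(s)\|$ for all $c\in C$. Hence there is a $c$ such that
$|\nu-\omega_c|\le\varepsilon$ on some nonempty clopen set $W_1\subset W$.

Let $U\subset P$ be the regular open set that corresponds to $W_1$, and take $\varphi\in U$. By
transitivity there are $t\ge0$ and $u\in\cU$ such that $d=c-tu$ satisfies $\varphi(d^*d)=0$. Then
$\widehat{d^*d}\le\varepsilon^2$ on a nonempty open subset of $U$. Because
$|\omega_d|^2=[\widehat{d^*d}]$, we have $|\nu-t\omega_u|\le2\varepsilon$ on a nonempty clopen set
$W_2\subset W_1$. On $W_2$, the function $\langle x\nu,\nu\rangle$ differs from the nonnegative
function $t^2\langle x\omega_u,\omega_u\rangle$ by at most
$4\varepsilon\|x\|(\|\nu\|+\varepsilon)$. As $W$ and $\varepsilon$ were arbitrary, continuity gives
$\langle x\nu,\nu\rangle\ge0$. Thus $x\ge0$.

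If $x$ commutes with $R_u$, then
$\langle x\omega_u,\omega_u\rangle=\langle R_ux\omega_1,R_u\omega_1\rangle
=\alpha_u(\langle x\omega_1,\omega_1\rangle)$. This proves the second assertion.
\end{proof}

\begin{lemma}\label{lemma:unique}
There is exactly one ucp map $\theta:F\otimes I(A)\to B(\Omegawk)$ that extends $L$. It is
determined by
\begin{equation}\label{e:formula}
\langle\theta(x)\omega_c,\omega_c\rangle=[(c^*xc)^\flat]\,,\qquad
x\in(F\otimes I(A))_\sa,\ c\in C\,.
\end{equation}
\end{lemma}

\begin{proof}
An extension $\theta$ exists because $B(\Omegawk)$ is injective. Let $x$ be self-adjoint and put
$g=\langle\theta(x)\omega_1,\omega_1\rangle$. Then $[\hat c]\le g$ whenever $c\in C_\sa$ and
$c\le x$.

We claim that $[x^\flat]\le g$. Otherwise there are a rational number $r$ and a nonempty open set
$U\subset P$ such that $g<r<x^\flat$ generically on $U$. Choose $\varphi\in U$ with
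$x^\flat(\varphi)>r$, and then $c\le x$ with $\varphi(c)>r$. Now $\hat c>r>g$ generically on a
neighbourhood of $\varphi$, which is impossible. This proves the claim, and the claim for $-x$
gives $g\le[x^\sharp]$. By Theorem \ref{theorem:generic}, $g=[x^\flat]$.

Since $\theta$ is a $C$-bimodule map and $\omega_c=L_c\omega_1$, formula \eqref{e:formula} follows
on replacing $x$ by $c^*xc$. By Lemma \ref{lemma:positive}, this formula determines $\theta(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Identify $A$ with its image in $\cE(A)$. We check the hypotheses of Lemma \ref{lemma:recognition}.

Let $\theta$ be as in Lemma \ref{lemma:unique}. For $u\in\cU$, the map
$R_u\theta(\cdot)R_u^{-1}$ is also a ucp extension of $L$, and so it equals $\theta$. Thus the
range of $\theta$ commutes with every $R_u$. Because $\theta$ is an $F$-bimodule map,
$\theta(1\otimes I(A))$ also commutes with $L_f$ for every $f\in F$. Hence $\theta$ maps $I(A)$
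into $\cE(A)$, which gives (a).

Let $x\in\cE(A)$ be self-adjoint with $x\not\le0$. By Lemma \ref{lemma:positive}, the function
$g=\langle x\omega_1,\omega_1\rangle$ satisfies $g\not\le0$. Lemma \ref{lemma:slices}(ii) provides
$c\in(F_k\otimes A)_\sa$ with $c\not\le0$ and $[\hat c]\le g$. The endomorphism $x-L_c$ commutes
with every $R_u$, so $L_c\le x$ by Lemma \ref{lemma:positive} again. Since $L(F_k)$ is a full
matrix algebra that commutes with $\cE(A)$, the map $f\otimes y\mapsto L_fy$ is a one-to-one
$*$-homomorphism on $F_k\otimes\cE(A)$. Therefore $c\le1\otimes x$, which gives (b).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Baire Elements of the Second Dual}\label{section:baire}

In this section $A$ is separable, and $G$ is a countable norm-dense subset of $\cU$. We regard
$A^{**}$ as a subalgebra of $C^{**}$, where it commutes with $F$, and we extend each $\pi_\varphi$
normally to $C^{**}$. For $x\in C^{**}$ put
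$\hat x(\varphi)=\langle\pi_\varphi(x)\xi_\varphi,\xi_\varphi\rangle$. If $x\in A^{**}$, this is
the value of $x$ at the state $\varphi|_A$. Let
\begin{align*}
\cB(A)&=\{x\in A^{**}:\ \hat x\mbox{ has the Baire property on } P\}\,,\\
\cN(A)&=\{x\in A^{**}:\ \hat x\mbox{ vanishes off a meagre subset of } P\}\,.
\end{align*}

\begin{theorem}\label{theorem:baire}
If $A$ is separable, then $\cB(A)$ is a C$^*$-subalgebra of $A^{**}$ that contains $A$, and
$\cN(A)$ is a closed ideal of $\cB(A)$. The canonical map $A\to\cB(A)/\cN(A)$ extends to a
$*$-isomorphism
\[
I(A)\,\cong\,\cB(A)/\cN(A)\,.
\]
\end{theorem}

We first check that these sets are algebras. We then show that, generically, the operators that
commute with $F$ come from $A^{**}$.

\begin{lemma}\label{lemma:algebra}
\begin{enumerate}
\item If $x\in C^{**}$ and $\hat x\ge0$ generically, then $\pi_\varphi(x)\ge0$ generically.
\item The elements $x\in C^{**}$ for which $\hat x$ has the Baire property form a
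C$^*$-algebra.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), it is generically true that $\hat x(\varphi^u)\ge0$ for all $u\in G$. This number is
$\langle\pi_\varphi(x)\zeta,\zeta\rangle$ with $\zeta=\pi_\varphi(u)\xi_\varphi$, and these vectors
are dense in the unit sphere of $H_\varphi$.

The elements in (ii) form a norm-closed self-adjoint subspace $\mathcal S$. Let $x\in\mathcal S$.
If $d\in C$ is invertible, then $\varphi\mapsto\varphi(d^*\cdot d)/\varphi(d^*d)$ is a
homeomorphism of $P$, and so $d^*xd\in\mathcal S$. For $c\in C$ with $\|c\|<1$ we deduce that
\[
c^*x=\frac14\sum_{l=0}^3i^l(1+i^lc)^*x(1+i^lc)\in\mathcal S\,.
\]
Hence $C\mathcal S\subset\mathcal S$. Now
$\widehat{x^*x}=\sup_{u\in G}|\widehat{u^*x}|^2$, so $x^*x\in\mathcal S$. By polarisation,
$\mathcal S$ is an algebra.
\end{proof}

\begin{lemma}\label{lemma:duality}
The equality $\pi_\varphi(A)''=\pi_\varphi(F)'$ holds generically.
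\end{lemma}

\begin{proof}
For $c\in C$ define functions $t_c\le s_c$ on $P$ by
\begin{align*}
t_c(\varphi)&=\sup\{|\varphi(c^*a)|:\ a\in A,\ \|a\|\le1\}\,,\\
s_c(\varphi)&=\sup\{|\langle X\xi_\varphi,\pi_\varphi(c)\xi_\varphi\rangle|:\
X\in\pi_\varphi(F)',\ \|X\|\le1\}\,.
\end{align*}
Clearly $t_c$ is lower semicontinuous. To see that $s_c$ is upper semicontinuous, let
$\varphi_n\to\varphi$ and let $X_n\in\pi_{\varphi_n}(F)'$ be contractions. Along any free
ultrafilter, put
\[
\beta(d,d')=\lim_n\,\langle X_n\pi_{\varphi_n}(d)\xi_{\varphi_n},
\pi_{\varphi_n}(d')\xi_{\varphi_n}\rangle\,,\qquad d,d'\in C\,.
\]
Then $|\beta(d,d')|\le\|\pi_\varphi(d)\xi_\varphi\|\,\|\pi_\varphi(d')\xi_\varphi\|$, and
$\beta(fd,d')=\beta(d,f^*d')$ for $f\in F$. So the form $\beta$ is given by a contraction in
$\pi_\varphi(F)'$, and $|\beta(1,c)|\le s_c(\varphi)$, as required.

Suppose that $\varphi$ is a vector state of $\sigma\otimes\tau$, where $\sigma$ and $\tau$ are
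irreducible representations of $F$ and $A$. Then $\pi_\varphi(A)''=\pi_\varphi(F)'$, and so
$s_c(\varphi)=t_c(\varphi)$ by Kaplansky's density theorem. The representations
$\sigma\otimes\tau$ separate the points of $C$, so by Lemma \ref{lemma:slices}(i) their vector
states are dense in $P$. Hence $\{s_c=t_c\}$ is a dense $G_\delta$ set for each $c$.

It is thus generically true that $s_c(\varphi^u)=t_c(\varphi^u)$ for all $c,u\in G$. For such a
$\varphi$, and for any contraction $X\in\pi_\varphi(F)'$, the inequality
\[
|\langle X\zeta,\eta\rangle|\le\sup\{|\langle\pi_\varphi(a)\zeta,\eta\rangle|:\
a\in A,\ \|a\|\le1\}
\]
holds for a dense set of pairs of unit vectors $\zeta,\eta$, and therefore for all pairs. It
follows that $X$ leaves invariant every closed $\pi_\varphi(A)$-invariant subspace. So $X$ commutes
with the projections of $\pi_\varphi(A)'$, and $X\in\pi_\varphi(A)''$. The reverse inclusion is
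trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:baire}]
By Lemma \ref{lemma:algebra}, $\cB(A)$ is a C$^*$-algebra, and $\cN(A)$ consists of those
$x\in A^{**}$ for which $\pi_\varphi(x)=0$ generically. So $\cN(A)$ is a closed ideal. It has zero
intersection with $A$ because $P$ is a Baire space. Let $q$ be the quotient map onto
$R=\cB(A)/\cN(A)$. Once more we check the hypotheses of Lemma \ref{lemma:recognition}.

Let $P_0$ be the set of all $\varphi\in P$ with $\pi_\varphi(A)''=\pi_\varphi(F)'$. For
$\varphi\in P_0$ this von Neumann algebra is a factor, since $\pi_\varphi$ is irreducible. It is
injective, being the commutant of a hyperfinite algebra. Let $z_\varphi\in A^{**}$ be the central
support of $\pi_\varphi|_A$, which is a minimal central projection, and let $z$ be the supremum of
the $z_\varphi$, $\varphi\in P_0$. Then $zA^{**}$ is a direct product of injective factors, and so
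$a\mapsto za$ extends to a ucp map $\Psi:I(A)\to zA^{**}$. For $\varphi\in P_0$ we have
$\pi_\varphi(z)=1$, and
\[
f\otimes x\longmapsto\langle\pi_\varphi(f)\pi_\varphi(\Psi(x))\xi_\varphi,\xi_\varphi\rangle
\]
defines a state of $F\otimes I(A)$ that extends $\varphi$. Therefore
$x^\flat\le\widehat{\Psi(x)}\le x^\sharp$ on $P_0$, for every $x\in I(A)_\sa$. By Theorem
\ref{theorem:generic} and Lemma \ref{lemma:duality}, $\widehat{\Psi(x)}$ agrees generically with
the semicontinuous function $x^\flat$. Hence $\Psi$ takes values in $\cB(A)$. As
$1-z\in\cN(A)$, the map $q\circ\Psi$ is ucp and fixes $A$ pointwise. This is (a).

Let $x\in\cB(A)_\sa$ with $q(x)\not\le0$. Then $[\hat x]\not\le0$, for otherwise Lemma
\ref{lemma:algebra}(i) would give $x_+\in\cN(A)$. By Lemma \ref{lemma:slices}(ii) there is
$c\in(F_k\otimes A)_\sa$ with $c\not\le0$ and $\hat c\le\hat x$ generically. By Lemma
\ref{lemma:algebra}(i), the element $(c-x)_+$ of $F_k\otimes\cB(A)$ is generically annihilated by
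$\pi_\varphi$. The same is then true of its matrix entries, which therefore lie in $\cN(A)$. Thus
$c\le1\otimes q(x)$. This is (b).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Regular Completions and Local Multiplier Algebras}\label{section:local}

A C$^*$-subalgebra $B\subset D$ is \emph{order dense} if each $x\in D_\sa$ is the least upper bound
of $\{b\in B_\sa:b\le x\}$. The regular monotone completion $\overline B$ is the monotone closure
of $B$ in $I(B)$, and $B$ is order dense in $\overline B$ \cite[Theorem 3.1]{hamana1981}.

The local multiplier algebra $\mloc(B)$ is the closure in $I(B)$ of the union of the multiplier
algebras $M(J)$ of the essential ideals $J$ of $B$ \cite[Corollary 4.3]{frank--paulsen2003}. It is
contained in $\overline B$: an increasing approximate unit $(e_\lambda)$ of $J$ has supremum $1$ in
$I(B)$, and so each positive $x\in M(J)$ is the supremum of the elements
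$x^{1/2}e_\lambda x^{1/2}$ of $J$. If $A\subset B\subset\overline A$, then
$\overline B=\overline A$. Hence the local multiplier algebras of $A$ of all orders lie in
$\overline A$.

\begin{theorem}\label{theorem:converse}
The following statements are equivalent for a separable C$^*$-algebra $A$.
\begin{enumerate}
\item $A$ has an essential postliminal ideal.
\item $\mloc(\mloc(A))=I(A)$.
\item $\overline A=I(A)$.
\item $A$ is order dense in $I(A)$.
\item $I(A)$ is the monotone closure of some separable C$^*$-subalgebra.
\end{enumerate}
If $A$ is separable and antiliminal, then there is a positive contraction $y\in I(A)$ such that
every state of $A$ has state extensions $\rho_0,\rho_1$ with $\rho_0(y)=0$ and $\rho_1(y)=1$.
\end{theorem}

That (i) implies the other statements is due to Hamana \cite{hamana1981} and Somerset
\cite{somerset2000}. The remaining assertions come from the following property of injective
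algebras. The idea of its proof is to constrain $y$ only through long averages, which a
perturbation of small rank hardly changes.

\begin{proposition}\label{prop:split}
Let $M$ be an injective C$^*$-algebra with no nonzero abelian projections, and let $\mathcal P$ be
a nonempty countable set of nonzero projections in $M$. There is a positive contraction $y\in M$
such that
\[
\|pyp\|=\|p(1-y)p\|=1\qquad\mbox{for all } p\in\mathcal P\,.
\]
\end{proposition}

\begin{proof}
Let $(p_j,\sigma_j)_{j\ge1}$ be a sequence in which each element of $\mathcal P\times\{0,1\}$
occurs infinitely often. We construct maps
\[
\Phi_j(x)=\frac1{n_j}\sum_{i=1}^{n_j}v_{ji}^*xv_{ji}\,,
\]
where $v_{ji}\in p_jM$ and $v_{ji}^*v_{jl}=\delta_{il}q_j$ for some nonzero projection $q_j$, so
that the following statement holds for every $j\ge0$.
\begin{quote}
$(*_j)$ For every pure state $\psi$ of $M$, every $\sigma\in\{0,1\}$, and every $\eta>0$, there is
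a positive contraction $y\in M$ such that $|\psi(y)-\sigma|<\eta$ and
\[
\|\Phi_k(y-\sigma_k)\|\le2^{1-k}-2^{-j}\,,\qquad1\le k\le j\,.
\]
\end{quote}
For $(*_0)$, take $y=\sigma1$. Assume $(*_{j-1})$, and put $\varepsilon=2^{-j-2}$.

\medskip
{\sc Step 1. Choice of $\Phi_j$.}
Apply $(*_{j-1})$ to a pure state that takes the value $1$ at $p_j$, with $\sigma=\sigma_j$ and
$\eta=\varepsilon$. Call the resulting element $y_0$. Since $|y_0-\sigma_j|$ is either $y_0$ or
$1-y_0$, the element $p_j|y_0-\sigma_j|p_j$ of $p_jMp_j$ has a spectral value smaller than
$\varepsilon$. So there is a nonzero projection $e\le p_j$ with
$\|e(y_0-\sigma_j)e\|\le\varepsilon$.

Let $S$ be the finite set consisting of $1$ and all $v_{ki}$ and $v_{ki}^*$ with $k<j$. Choose an
integer $N\ge4\pi/\varepsilon$, put $r=|S|^N$, and choose $n_j\ge2r/\varepsilon$. A nonabelian
projection in an AW$^*$-algebra majorises two nonzero, orthogonal, equivalent projections. By
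iteration, $e$ majorises $n_j$ such projections. Choose partial isometries $v_{ji}$ with these as
final projections and with a common initial projection $q_j$. Then
\begin{equation}\label{e:base}
\|\Phi_j(y_0-\sigma_j)\|\le\varepsilon\,.
\end{equation}

\medskip
{\sc Step 2. A solution in $M^{**}$.}
Let $\psi,\sigma,\eta$ be given, and let $y_1$ be the element that $(*_{j-1})$ provides for them.
The GNS representation of $\psi$, with cyclic vector $\xi\in H$, corresponds to a direct summand
$B(H)$ of $M^{**}$. Let $Q_m\in B(H)$ be the projection onto the span of $S^m\xi$, where
$S^0=\{1\}$. Put $Q_{-1}=0$, $D_m=Q_m-Q_{m-1}$, and
\[
T=\frac\pi{2N}\sum_{m=0}^{N-1}Q_m\,.
\]
Then $T$ has rank at most $r$, and $T\xi=\frac\pi2\xi$. If $s\in S$, both $s$ and $s^*$ map $Q_mH$
into $Q_{m+1}H$. Hence $[Q_m,s]=D_msD_{m+1}-D_{m+1}sD_m$. The $D_m$ are pairwise orthogonal, so
$\|[T,s]\|\le\pi/N$. The same bound then holds for $[e^{\pm iT},s]$, and thus for the commutators
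of $s$ with the elements $g=\sin T$ and $h=\cos T$ of $M^{**}$. Define
\[
Y=gy_1g+hy_0h\,.
\]
This is a positive contraction. Since $g\xi=\xi$ and $h\xi=0$, we have $\psi(Y)=\psi(y_1)$.

Let $k<j$. Then $Y-\sigma_k=g(y_1-\sigma_k)g+h(y_0-\sigma_k)h$. By the commutator estimates,
$\Phi_k(Y-\sigma_k)$ is within $4\pi/N$ of
$g\Phi_k(y_1-\sigma_k)g+h\Phi_k(y_0-\sigma_k)h$. As $g^2+h^2=1$, it follows that
\begin{equation}\label{e:old}
\|\Phi_k(Y-\sigma_k)\|\le2^{1-k}-2^{1-j}+\varepsilon\,,\qquad k<j\,.
\end{equation}

Next consider $d=Y-y_0=gy_1g+(h-1)y_0h+y_0(h-1)$. This is a self-adjoint contraction in the summand
$B(H)$. The first two terms have range inside that of $T$, and the third has rank at most $r$, so
${\rm Tr}\,|d|\le2r$. For a unit vector $\zeta\in H$, the vectors $v_{ji}\zeta$ are pairwise
orthogonal and of norm at most $1$. Therefore
$|\langle\Phi_j(d)\zeta,\zeta\rangle|\le n_j^{-1}{\rm Tr}\,|d|\le\varepsilon$. Together with
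\eqref{e:base}, this gives
\begin{equation}\label{e:new}
\|\Phi_j(Y-\sigma_j)\|\le2\varepsilon\,.
\end{equation}

\medskip
{\sc Step 3. A solution in $M$.}
Put $Z_k=\Phi_k(Y-\sigma_k)$ for $k\le j$. By Kaplansky's density theorem there are nets, on a
common index set, of positive contractions $y_\lambda\in M$ and of elements $z_{k\lambda}\in M$
with $\|z_{k\lambda}\|\le\|Z_k\|$, which converge weak$^*$ to $Y$ and to $Z_k$. The net
\[
\Bigl(\psi(y_\lambda)-\psi(Y),\ \bigl(\Phi_k(y_\lambda-\sigma_k)-z_{k\lambda}\bigr)_{k\le j}\Bigr)
\]
tends weakly to zero in $\mathbb C\oplus M^j$, so it has convex combinations of arbitrarily small
norm. We obtain a positive contraction $y\in M$ with $|\psi(y)-\sigma|<\eta$ and
$\|\Phi_k(y-\sigma_k)\|\le\|Z_k\|+\varepsilon$ for all $k\le j$. In view of \eqref{e:old},
\eqref{e:new}, and $4\varepsilon=2^{-j}$, this proves $(*_j)$.

\medskip
{\sc Step 4. Passage to the limit.}
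For each $j$ choose a positive contraction that satisfies the norm inequalities of $(*_j)$.
Represent $M$ faithfully and unitally on a Hilbert space $K$, and let $Y_\infty\in B(K)$ be a
weak$^*$ cluster point of this sequence. Then $\|\Phi_k(Y_\infty-\sigma_k)\|\le2^{1-k}$ for all
$k$. Because $M$ is injective, there is a conditional expectation $E:B(K)\to M$, and it commutes
with each $\Phi_k$. So $y=E(Y_\infty)$ satisfies the same inequalities. If $\sigma_k=1$, then
\[
\|p_kyp_k\|\ge\|\Phi_k(p_kyp_k)\|=\|\Phi_k(y)\|\ge\|q_k\|-2^{1-k}=1-2^{1-k}\,.
\]
If $\sigma_k=0$, the same holds with $1-y$ in place of $y$. Each pair $(p,\sigma)$ occurs for
infinitely many $k$, and the result follows.
\end{proof}

\begin{lemma}\label{lemma:invisible}
Let $M\ne\{0\}$ be as in Proposition \ref{prop:split}, and let $B\subset M$ be a separable
C$^*$-subalgebra. There is a nonzero positive contraction $y\in M$ such that $b\le0$ whenever
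$b\in B_\sa$ satisfies $b\le y$ or $b\le1-y$.
\end{lemma}

\begin{proof}
For each $b$ in a countable dense subset of $B_\sa$, and each rational $t$ smaller than the largest
point of the spectrum of $b$, choose a nonzero projection $p\in M$ with $pbp\ge tp$. Apply
Proposition \ref{prop:split} to the set $\mathcal P$ of these projections. If $b\in B_\sa$ and
$b\not\le0$, then $pbp\ge\delta p$ for some $p\in\mathcal P$ and $\delta>0$. So $b\le y$ would give
$\|p(1-y)p\|\le1-\delta$, and $b\le1-y$ would give $\|pyp\|\le1-\delta$.
\end{proof}

\begin{lemma}\label{lemma:summand}
If $A$ has no essential postliminal ideal, then there is a nonzero central projection $z\in I(A)$
such that $zI(A)$ has no nonzero abelian projections. If $A$ is antiliminal, one can take $z=1$.
\end{lemma}

\begin{proof}
Let $J_0$ be the largest postliminal ideal of $A$, and let $J$ be its annihilator in $A$. Then
$J\ne\{0\}$, and $J=A$ in the antiliminal case. Let $z$ be the supremum in $I(A)$ of the range
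projections of the elements of $J$. It commutes with the unitaries of $A$. By rigidity,
conjugation by $2z-1$ is the identity map of $I(A)$, and so $z$ is central.

Suppose that $e\le z$ is a nonzero abelian projection. The closed ideal $K$ of $I(A)$ generated by
$e$ is Morita equivalent to the abelian algebra $eI(A)e$, and hence is postliminal. Thus
$K\cap A\subset J_0$. It follows that $K\cap A$ annihilates $J$, and therefore annihilates $z$. But
$K\subset zI(A)$, so $K\cap A=\{0\}$. This is impossible because $I(A)$ is essential.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:converse}]
Somerset's theorem \cite[Theorem 2.8]{somerset2000}, as quoted in \cite[Section 4]{afm}, gives (ii)
for separable postliminal algebras. Neither $\mloc(A)$ nor $I(A)$ changes when $A$ is replaced by
an essential ideal, so (i) implies (ii). The remarks at the start of this section show that (ii)
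implies (iii), and that (iii) implies (iv) and (v).

Assume (iv) or (v). Then some separable C$^*$-algebra $B$ with $A\subset B\subset I(A)$ is order
dense in $I(A)$. Indeed, in case (v) we may enlarge the given subalgebra to a separable
$B\supset A$, and then $I(B)=I(A)=\overline B$. Suppose that (i) fails. Take $z$ as in Lemma
\ref{lemma:summand}, and let $y$ be given by Lemma \ref{lemma:invisible} for $zB\subset zI(A)$. If
$b\in B_\sa$ and $b\le y$, then $zb\le y$ and $(1-z)b\le0$, whence $b\le0$. Order density now
forces $y\le0$, a contradiction. So (i) holds.

If $A$ is antiliminal, apply Lemma \ref{lemma:invisible} to $A\subset I(A)$. For every state
$\varphi$ of $A$ we get $\sup\{\varphi(a):a\in A_\sa,\ a\le y\}=0$ and
$\inf\{\varphi(a):a\in A_\sa,\ a\ge y\}=1$. The Hahn--Banach theorem provides $\rho_0$ and
$\rho_1$.
\end{proof}

Theorem \ref{theorem:converse} applies to every unital, simple, separable C$^*$-algebra of infinite
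dimension, such as a UHF algebra, a Cuntz algebra, or $C_r^*(\mathbb F_2)$. For these algebras
$\overline A$ is not injective, and $I(A)$ is not countably generated as a monotone complete
algebra. Separability is necessary here, as the hyperfinite ${\rm II}_1$ factor satisfies (ii),
(iii), and (iv), but not (i).

The element $y$ also explains the role of the Fermion algebra. Let $A$ be separable and
antiliminal. By rigidity, the separable inclusion $A\subset C^*(A,y)$ has a unique
pseudo-expectation, and yet no pure state of $A$ extends uniquely to $C^*(A,y)$. So Theorem
\ref{theorem:generic} fails with $\mathbb C$ in place of $F$. If the same replacement is made in
Sections \ref{section:fields} and \ref{section:baire}, the proofs of condition (b) go through with
$k=0$. In the resulting algebras, therefore, every nonzero positive element majorises some
$a\in A_\sa$ with $a\not\le0$. The element $y$ shows that $I(A)$ does not have this property.

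%%%%%%%%%%%%%%%%%%%%%%%%%%% bibliography %%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
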